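\documentclass[a4paper,10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\lf}{\mathfrak{l}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\rf}{\mathfrak{r}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\zz}{\mathfrak{z}}
\newcommand{\Nil}{\mathcal{N}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\qmod}{{/\!\!/}}

\begin{document}

\title{Visible Representations Are Polar}
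\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a finite dimensional module over a complex reductive group $G$. It is called visible if its nullcone consists of finitely many orbits, as happens for the isotropy module of a symmetric Lie algebra. We prove that every visible module is polar: it has a Cartan subspace, a Weyl group and a Chevalley restriction theorem. For connected $G$ it follows that $\C[V]^G$ is a polynomial algebra over which $\C[V]$ is free. This is Popov's conjecture for visible modules. The proof uses no classification. It rests on a characterization of polar modules by the dimension of fibres in the symplectic reduction of $V\oplus V^*$. We then extend the description of sheets by Jordan classes to all visible modules, and we determine the normalization of their symplectic reductions.
\end{abstract}

\section*{Introduction}

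Let $G$ be a complex reductive group with Lie algebra $\g$, and let $V$ be a finite dimensional $G$-module. Write $\pi:V\to V\qmod G$ for the quotient map and $\Nil:=\pi^{-1}(\pi(0))$ for the nullcone. The \emph{sheets} of $V$ are the irreducible components of the sets $V^{(m)}:=\{v\in V\mid \dim G.v=m\}$, see \cite{BK}. The module $V$ is \emph{visible} if $\Nil$ contains finitely many orbits \cite{Kac}. It is \emph{polar} if there is a vector $v$, whose orbit is closed and of maximal dimension among closed orbits, such that
\[
\cc:=\{x\in V\mid \g.x\subset\g.v\}
\]
has the same dimension as $V\qmod G$ \cite{DK}. One then calls $\cc$ a \emph{Cartan subspace}.

\smallskip

We begin with the classical examples. By Kostant \cite{Ko}, the adjoint module has finitely many nilpotent orbits, and its polynomial functions form a free module over the invariants. Kostant and Rallis \cite{KR} proved the same for the module $\pp$ attached to a symmetric Lie algebra $\kk\oplus\pp$, and Vinberg \cite{Vi} treated all periodic gradings. These modules are both visible and polar, and the study of their sheets uses both properties. A sheet is described through its dense Jordan class, whose datum consists of a subspace of $\cc$ and a nilpotent orbit of a centralizer. We refer to \cite{BK} for Lie algebras, to \cite[Chapter 39]{TY} and \cite{Bu,BH} for symmetric Lie algebras, and to \cite{CES} for periodic gradings. In the work of Bulois \cite{Bu}, which is our starting point, the intersections of Jordan classes with $\pp$ are controlled by the Cartan subspace and its Weyl group.

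In all these cases the Cartan subspace comes from the bracket of an ambient Lie algebra. For a general module there is no bracket, and visibility and polarity have been treated as separate hypotheses, see for instance \cite{BLLT}. For irreducible modules of simple groups they can be compared through the lists of \cite{Kac,DK}. We know of no general result deducing a Cartan subspace from the finiteness of the number of nilpotent orbits.

A related problem goes back to 1976. If $V$ is visible, all fibres of $\pi$ have the same dimension. Popov \cite{Po} conjectured that this equidimensionality forces $\C[V]$ to be free over $\C[V]^G$ when $G$ is connected and semisimple. The conjecture is usually stated for all connected reductive groups. It has been checked by classification for simple groups \cite{Sc}, for irreducible modules \cite{Li} and for groups with two simple factors \cite{We2}. It is also known for tori \cite{We1} and for quotients of dimension two \cite{Ke}.

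\smallskip

The main result of this paper (Theorem~\ref{main}) is the following.
\begin{center}
\emph{Every visible module of a complex reductive group is polar.}
\end{center}
Combined with the results of Dadok and Kac \cite{DK}, it shows that the quotient of a visible module of a connected group is $\cc/W$, where $W$ is a complex reflection group. In particular, Popov's conjecture holds for all visible modules.

Section~\ref{general} collects the facts we need on slices and on polar modules.

In Section~\ref{criterion} we consider an arbitrary module. The cotangent bundle of the principal stratum of $V\qmod G$ has a closure $\Rr$ in $(V\oplus V^*)\qmod G$. We introduce a condition, labelled \eqref{spade}, on the dimension of two fibres of $\Rr$, and we prove that it is equivalent to polarity (Theorem~\ref{crit}). The main point is that \eqref{spade} keeps certain conormal spaces of orbits away from the nullcone of $V^*$. These spaces then move in an \emph{affine} open subset of a Grassmannian. They are parametrized by a projective space, up to codimension two, so they cannot move at all.

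In Section~\ref{visible} we check \eqref{spade} for visible modules. We then construct their Jordan classes and describe the closed orbits in the zero fibre of the moment map.

Section~\ref{last} contains the main theorem. Besides the statements above, it gives the structure of the sheets. It also shows that the morphism from $(\cc\oplus\cc^*)/W$ to the symplectic reduction of $V\oplus V^*$ is bijective. This is the first of the two assertions into which Bulois, Lehn, Lehn and Terpereau divide their conjecture in \cite[\S3]{BLLT}. We do not prove the second one, and we do not prove Popov's conjecture for modules which are not visible.

\section{Generalities}\label{general}

\subsection{Notation}\label{notation}

Varieties are defined over $\C$, and limits of sequences refer to the classical topology. We replace $G$ by its image in $\mathrm{GL}(V)$. Set $X:=V\qmod G$ and $n:=\dim X$. The integer $n$ is the \emph{rank} of $V$, and the point $\pi(0)$ is simply written $0$. The corresponding objects for $V^*$ are denoted by $\pi^\vee$, $X^\vee$, $\Nil^\vee$. For another module $N$ we write $\Nil(N)$ for its nullcone. The annihilator of a subspace $E$ of $V$, resp.~$V^*$, is $E^0\subset V^*$, resp.~$E^0\subset V$.

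When $V$ is visible, every fibre of $\pi$ contains finitely many orbits, see \cite{Kac} or \cite[\S4]{BLLT}. Visibility and polarity depend only on the identity component of $G$.

Fix a maximal compact subgroup $K\subset G$ and a $K$-invariant Hermitian product $(\cdot|\cdot)$ on $V$, linear in the first variable. Orthogonal complements are denoted by $\perp$ and adjoints by $*$. Both $G$ and $\g$ are stable under $*$. As in \cite{BLLT}, we use the antilinear bijection
\[
\Phi:V\to V^*,\qquad \Phi(v):=(\cdot|v).
\]
It satisfies $\Phi(g.v)=(g^*)^{-1}.\Phi(v)$, $\Phi(\g.v)=\g.\Phi(v)$ and $\Phi(E^\perp)=E^0$. Thus $\Phi$ sends orbits to orbits and $\Nil$ to $\Nil^\vee$. Moreover $\dim X^\vee=n$, and $V^*$ is visible if and only if $V$ is.

A vector $v$ is \emph{minimal} if $(\g.v|v)=0$. By the theorem of Kempf and Ness \cite{KN}, an orbit is closed if and only if it contains a minimal vector. Its minimal vectors then form one $K$-orbit, and their stabilizers are stable under $*$. We will also use the following elementary remark: if $G.v$ is closed in $V$ and $G_v.\xi$ is closed in $V^*$, then $G.(v,\xi)$ is closed in $V\oplus V^*$.

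Choose homogeneous systems of parameters $f_1,\dots,f_n$ of $\C[V]^G$ and $f_1^\vee,\dots,f_n^\vee$ of $\C[V^*]^G$, all of the same degree $d$. The continuous invariant functions
\[
\nu(v):=\max_i|f_i(v)|^{1/d},\qquad \nu^\vee(\xi):=\max_i|f^\vee_i(\xi)|^{1/d}
\]
are homogeneous of degree one, and they vanish exactly on $\Nil$ and $\Nil^\vee$.

\subsection{Slices and principal orbits}\label{slices}

Let $v$ be minimal and $L:=G_v$. The \emph{slice} at $v$ is the $L$-module $N_v:=(\g.v)^\perp$, which contains $v$. We use the results of Luna \cite{Lu} in the following form.

\begin{thm}\label{luna}
{\rm (i)} There is an open neighbourhood $S$ of $v$ in $N_v$, which is the preimage of an open subset of $N_v\qmod L$, with the following properties. The maps $G\times_LS\to V$ and $S\qmod L\to X$ are \'etale, and the first one sends each fibre of the quotient map of $G\times_LS$ isomorphically onto a fibre of $\pi$. In particular,
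\[
G\times_L\bigl(v+\Nil(N_v)\bigr)\cong\pi^{-1}(\pi(v)).
\]
For $p\in S$ one has $G_p=L_p$, and $G.p$ is closed if and only if $L.p$ is closed.

{\rm (ii)} The variety $X$ is a finite union of locally closed irreducible strata, indexed by the conjugacy classes of stabilizers of closed orbits. The stratum of $\pi(v)$ has dimension $\dim N_v^L$.
\end{thm}

The open stratum $X_\pr$ is called \emph{principal}. It corresponds to the smallest conjugacy class of stabilizers. A vector is \emph{principal} if its orbit is closed and lies over $X_\pr$. The principal vectors form a locally closed subvariety $V_\pr$, fibred over $X_\pr$ with fibre $G/H$, where $H$ is the stabilizer of one of them. If $v$ is principal and minimal, and $H=G_v$, there is an orthogonal decomposition
\begin{equation}\label{prslice}
N_v=N_v^H\oplus N_v',\qquad \dim N_v^H=n,\qquad \C[N_v']^H=\C .
\end{equation}
A minimal vector $v$ has the same stabilizer as $\Phi(v)$. Therefore $\Phi(V_\pr)=V^*_\pr$, and the two modules have the same principal stabilizers.

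\begin{lm}\label{fixed}
Let $H$ be a principal stabilizer and $x\in V^H$. If $\pi(x)\in X_\pr$, then $x$ is principal and $G_x=H$.
\end{lm}

\begin{proof}
By Theorem~\ref{luna}(i), $G_x$ is contained in a conjugate of $H$. It contains $H$, so $G_x=H$. Thus $G.x$ has the same dimension as the closed orbit in its closure, and it is closed.
\end{proof}

\begin{defi}
For $v\in V_\pr$ and $\xi\in V^*_\pr$ we set
\[
\Xi_v:=\bigl((\g.v)^0\bigr)^{G_v}\subset V^*,\qquad \Xi_\xi:=\bigl((\g.\xi)^0\bigr)^{G_\xi}\subset V .
\]
\end{defi}

These spaces have dimension $n$. They are the cotangent spaces of $X$ at $\pi(v)$ and of $X^\vee$ at $\pi^\vee(\xi)$. If $v$ is minimal and $H=G_v$, then
\begin{equation}\label{xi}
\Xi_v=\Phi(N_v^H),\qquad \Xi_{\Phi(v)}=N_v^H .
\end{equation}

\subsection{Polar modules}

Call $v$ \emph{regular} if $G.v$ is closed and of maximal dimension among closed orbits. Principal vectors are regular. For regular $v$, the space $\cc_v:=\{x\mid\g.x\subset\g.v\}$ has dimension at most $n$ \cite[Proposition 2.2]{DK}. It is a Cartan subspace when equality holds. The next theorem summarizes what we need from \cite[\S2]{DK}; see also \cite[\S3]{BLLT}.

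\begin{thm}[Dadok--Kac]\label{dk}
Let $\cc=\cc_v$ be a Cartan subspace of $V$ and $W:=N_G(\cc)/Z_G(\cc)$.

{\rm (i)} The algebra $\g_v$ annihilates $\cc$. The orbits meeting $\cc$ are exactly the closed orbits. One can choose $K$ and the Hermitian product so that $(\g.\cc|\cc)=0$.

{\rm (ii)} The group $W$ is finite and restriction gives an isomorphism $\C[V]^G\cong\C[\cc]^W$. If $G$ is connected, $W$ is generated by complex reflections.

{\rm (iii)} With the choices made in {\rm (i)}, $\cc$ is a Cartan subspace of the $G_s$-module $N_s$ for every $s\in\cc$.
\end{thm}

\section{A criterion for polarity}\label{criterion}

In this section $G$ is connected and $V$ is any $G$-module of rank $n\geqslant1$. Modules of rank zero are polar.

\subsection{The variety $\Rr$}

The moment map $\mu:V\oplus V^*\to\g^*$ is given by $\mu(v,\xi)(y)=\langle y.v,\xi\rangle$. Its zero fibre is
\[
\Lambda:=\{(v,\xi)\mid \xi\in(\g.v)^0\}=\{(v,\xi)\mid v\in(\g.\xi)^0\}.
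\]
For a symmetric Lie algebra this is the commuting variety of $\pp$. Let $q$ be the quotient map of $V\oplus V^*$, and consider the following subsets of $\Lambda$:
\[
\Omega:=\{(v,\xi)\mid v\in V_\pr,\ \xi\in\Xi_v\},\qquad
\Omega^\vee:=\{(v,\xi)\mid \xi\in V^*_\pr,\ v\in\Xi_\xi\}.
\]

\begin{lm}\label{R}
All orbits in $\Omega\cup\Omega^\vee$ are closed. The sets $q(\Omega)$ and $q(\Omega^\vee)$ have the same closure $\Rr$, which is irreducible of dimension $2n$.
\end{lm}

\begin{proof}
The first assertion follows from the remark in \S\ref{notation}. The variety $\Omega$ is a vector bundle of rank $n$ over $V_\pr$. So it is irreducible of dimension $2n+\dim G/H$. Its orbits are closed and of dimension $\dim G/H$, hence $\dim q(\Omega)=2n$.

The condition $\pi^\vee(\xi)\in X^\vee_\pr$ defines an open subset of $\Omega$. This subset is not empty, since it contains $(v,\Phi(v))$ for $v$ minimal and principal. By Lemma~\ref{fixed} applied to $V^*$, its points satisfy $\xi\in V^*_\pr$ and $G_\xi=G_v$, so they belong to $\Omega^\vee$. Exchanging $V$ and $V^*$ completes the proof.
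\end{proof}

Let $p:\Rr\to X$ and $p^\vee:\Rr\to X^\vee$ be the two projections. The condition which will turn out to characterize polar modules is
\begin{equation}\label{spade}
\dim p^{-1}(0)\leqslant n\quad\text{and}\quad\dim (p^\vee)^{-1}(0)\leqslant n.
\tag{$\spadesuit$}
\end{equation}
It is symmetric in $V$ and $V^*$.

\subsection{Conormal spaces and the nullcone}

\begin{prop}\label{vanish}
Assume \eqref{spade}. Let $F\in\C[V\oplus V^*]^G$ be homogeneous of degree $a$ on $V$ and of degree $b>0$ on $V^*$. Then $F$ vanishes on $(p^\vee)^{-1}(0)$.
\end{prop}

\begin{proof}
Say that $\xi\in V^*_\pr$ is \emph{good} if $\Xi_\xi\cap\Nil=\{0\}$. This is an open condition, invariant under $G$ and under scalar multiplication. Suppose that no $\xi$ is good. The pairs $(x,\xi)\in\Omega^\vee$ with $x\in\Nil$ then form a set of dimension at least $n+1+\dim G/H$. Their orbits are closed, so their image under $q$ has dimension at least $n+1$. This image lies in $p^{-1}(0)$, which contradicts \eqref{spade}. Hence good vectors exist.

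If $\xi$ is good, $\nu$ is bounded below on the unit sphere of $\Xi_\xi$. So there is a constant $C_\xi$ such that
\begin{equation}\label{bound}
|F(x,t\xi)|\leqslant C_\xi\,\nu(x)^a\,\nu^\vee(t\xi)^b\qquad\text{for all $x\in\Xi_\xi$, $t\in\C$.}
\end{equation}

The points $q(x,\xi)$, with $\xi$ good and $x\in\Xi_\xi$, form a dense constructible subset of $\Rr$. Let $\Rr^\circ$ be its Zariski interior and $B:=\Rr\smallsetminus\Rr^\circ$. Then $\dim B\leqslant2n-1$. Consider
\[
\theta:=(f_1^\vee,\dots,f_n^\vee):\Rr\to\C^n,
\]
and let $\ell\subset\C^n$ be a general line through the origin. The set $\theta^{-1}(\ell)$ is defined by $n-1$ equations in $\Rr$, so each of its components has dimension at least $n+1$. On the other hand, $\theta^{-1}(0)=(p^\vee)^{-1}(0)$ has dimension at most $n$ by \eqref{spade}. The set $B\cap\theta^{-1}(\ell\smallsetminus\{0\})$ is a general fibre of a morphism from $B\smallsetminus\theta^{-1}(0)$ to $\mathbb P^{n-1}$, so it also has dimension at most $n$. It follows that
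\[
D:=\Rr^\circ\cap\theta^{-1}(\ell\smallsetminus\{0\})
\]
is dense in $\theta^{-1}(\ell)$. Being constructible, it is also dense for the classical topology.

The map $X^\vee\to\C^n$ is finite, so only finitely many $\C^\times$-orbits of $X^\vee$ lie over $\ell\smallsetminus\{0\}$. Hence there are good vectors $\xi_1,\dots,\xi_k$ such that every point of $D$ has the form $q(x,t\xi_i)$ with $x\in\Xi_{\xi_i}$. By \eqref{bound}, an inequality $|F|\leqslant C\nu^a(\nu^\vee)^b$ holds on $D$. By continuity it holds on $\theta^{-1}(0)$, where the right hand side is zero.
\end{proof}

\begin{cor}\label{nonil}
Assume \eqref{spade}.

{\rm (i)} The morphism $(p,p^\vee):\Rr\to X\times X^\vee$ is finite.

{\rm (ii)} Suppose that $q(v,\xi)\in\Rr$ and that $G.v$ and $G_v.\xi$ are closed. If $\xi\in\Nil^\vee$, then $\xi=0$.

{\rm (iii)} For $v\in V_\pr$ and $\xi\in V_\pr^*$ one has $\Xi_v\cap\Nil^\vee=\{0\}$ and $\Xi_\xi\cap\Nil=\{0\}$.
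\end{cor}

\begin{proof}
(i) By Proposition~\ref{vanish}, every homogeneous invariant of positive degree vanishes on the fibre over $(0,0)$. This fibre is thus a point, and the morphism is graded.

(ii) Proposition~\ref{vanish} gives $q(v,\xi)=q(v,0)$. Both orbits are closed, so they coincide.

(iii) The first equality is a special case of (ii). The second follows by symmetry.
\end{proof}

\subsection{Strata of codimension one}\label{codimone}

Fix a minimal principal vector $v_0$, and set
\[
H:=G_{v_0},\qquad \xi_0:=\Phi(v_0),\qquad \cc:=N_{v_0}^H=\Xi_{\xi_0},\qquad \cc_\pr:=\cc\cap\pi^{-1}(X_\pr).
\]
Our aim is to show that $\cc$ is a Cartan subspace. The set $\cc_\pr$ is an open cone of $\cc$ containing $v_0$. By Lemma~\ref{fixed}, each $x\in\cc_\pr$ is principal with stabilizer $H$. Since $x\in(\g.\xi_0)^0$, we have
\begin{equation}\label{taut}
\xi_0\in\Xi_x\qquad\text{for all $x\in\cc_\pr$.}
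\end{equation}

Let $\mathrm{Gr}$ be the Grassmannian of $n$-dimensional subspaces of $V^*$, and set
\[
\Uu:=\bigl\{E\in\mathrm{Gr}\mid E\cap\Nil^\vee=\{0\}\bigr\}.
\]

\begin{lm}\label{affine}
The variety $\Uu$ is affine.
\end{lm}

\begin{proof}
The resultant of the $n$ forms $f^\vee_i|_E$ on the $n$-dimensional space $E$ is a section of a positive power of the Pl\"ucker line bundle, see \cite[Chapters 3 and 13]{GKZ}. The set $\Uu$ is the complement of the zero locus of this section, and the Pl\"ucker bundle is ample.
\end{proof}

Under \eqref{spade}, the space $\Xi_x$ belongs to $\Uu$ for all $x\in\cc_\pr$. The next lemma shows that it does not leave $\Uu$ in codimension one.

\begin{lm}\label{limit}
Assume \eqref{spade}. Let $(x_j)$ be a sequence in $\cc_\pr$ converging to a point $x$ such that $\pi(x)$ lies in a stratum of codimension one. Then a subsequence of $(\Xi_{x_j})$ converges to a point of $\Uu$.
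\end{lm}

\begin{proof}
Let $w$ be a minimal vector with $\pi(w)=\pi(x)$. Set $L:=G_w$ and write $N_w=N_w^L\oplus U$ as an orthogonal sum of $L$-modules. By Theorem~\ref{luna}, $\dim N_w^L=n-1$ and $\dim U\qmod L=1$. Thus $U\qmod L$ is a normal curve with a contracting $\C^\times$-action, that is, an affine line. Choose a nonzero vector $u\in U$ which is minimal for $L$. Every closed $L$-orbit of $U$ meets the line $\C u$. Theorem~\ref{luna}(i) then gives, for large $j$, elements $g_j\in G$ such that
\[
x_j':=g_j.x_j=w+z_j+s_ju,\qquad z_j\in N_w^L,\quad s_j\in\C,\quad z_j\to0,\quad s_j\to0 .
\]
The stabilizer of $x'_j$ is its stabilizer in $L$. Since $x_j$ is principal and $w$ is not, $s_j\neq0$, and this stabilizer is $H':=L_u$.

We first compute the limit of $\Xi_{x'_j}$. Write $\g=\lf\oplus\mf$ with $\lf=\mathrm{Lie}\,L$. Then $\g.x_j'=\mf.x_j'+\lf.u$. The spaces $\mf.x'_j$ converge to $\mf.w=\g.w$, which is orthogonal to $\lf.u$. Hence $\g.x_j'$ converges to $\g.w\oplus\lf.u$. All these spaces are stable under the reductive group $H'$, so taking annihilators and $H'$-fixed vectors commutes with the limit. Therefore $\Xi_{x_j'}$ converges to
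\[
E:=\bigl((\g.w\oplus\lf.u)^0\bigr)^{H'},\qquad\dim E=n .
\]
The space $N_w^L\oplus\C u$ has dimension $n$, is fixed by $H'$ and is orthogonal to $\g.w\oplus\lf.u$. As $H'$ is stable under $*$, we get $E=\Phi(N_w^L\oplus\C u)$.

Let $\xi\in E$. The vectors of $N_w^L\oplus\C u$ are minimal for $L$, so $L.\xi$ is closed. Moreover $(w,\xi)$ is a limit of points of $\Omega$, so $q(w,\xi)\in\Rr$. Corollary~\ref{nonil}(ii) now shows that $E\in\Uu$.

It remains to control the elements $g_j$. By \eqref{taut}, $g_j.\xi_0\in\Xi_{x'_j}$. This sequence is bounded. Otherwise a subsequence of $g_j.\xi_0/\|g_j.\xi_0\|$ would converge to a unit vector of $E$, and $\nu^\vee$ would vanish on that vector because $\nu^\vee(g_j.\xi_0)$ is constant. This is impossible since $E\in\Uu$.

The orbit $G.\xi_0\cong G/H$ is closed. So, after passing to a subsequence, the cosets $g_jH$ converge in $G/H$. The group $H$ fixes $x_j$, so we are free to multiply $g_j$ on the right by elements of $H$. We may therefore assume that $g_j$ converges to some $g\in G$. Then $\Xi_{x_j}=g_j^{-1}.\Xi_{x'_j}$ converges to $g^{-1}.E$, which belongs to $\Uu$.
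\end{proof}

\begin{prop}\label{orth}
If \eqref{spade} holds, then $(\g.\cc|\cc)=0$.
\end{prop}

\begin{proof}
For $x\in\cc_\pr$, the space $\Xi_x=(V^*)^H\cap(\g.x)^0$ has constant dimension. So $\gamma(x):=\Xi_x$ defines a morphism $\gamma:\cc_\pr\to\mathrm{Gr}$, and $\gamma(tx)=\gamma(x)$ for $t\in\C^\times$. Since $\cc$ is smooth and $\mathrm{Gr}$ is projective, $\gamma$ extends to the complement of a closed subset of codimension at least two.

By Corollary~\ref{nonil}(iii), $\cc\cap\Nil=\{0\}$. Hence $\cc\to X$ is finite, and the preimage in $\cc$ of the strata of codimension at least two has codimension at least two. Removing both sets, we obtain an open subset $\cc'\subset\cc$, with complement of codimension at least two, on which $\gamma$ is defined. Corollary~\ref{nonil}(iii) and Lemma~\ref{limit} give $\gamma(\cc')\subset\Uu$.

Let $\varphi$ be a regular function on $\Uu$. Then $\varphi\circ\gamma$ extends to a polynomial on $\cc$. It is invariant under scalar multiplication, hence constant. By Lemma~\ref{affine}, $\gamma$ is constant. Using \eqref{xi}, we get $\Xi_x=\Xi_{v_0}=\Phi(\cc)$ for all $x\in\cc_\pr$. So $(\g.x|\cc)=0$ on a dense subset of $\cc$, and therefore on all of $\cc$.
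\end{proof}

\subsection{The Cartan subspace}

We keep the notation of \S\ref{codimone}. Proposition~\ref{orth} controls the $H$-fixed part of $\g.x$. The rest is handled by the following statement, in which \eqref{spade} is no longer needed.

\begin{prop}\label{tangent}
If $(\g.\cc|\cc)=0$, then $\cc$ is a Cartan subspace.
\end{prop}

\begin{proof}
Let $x,x'\in\cc_\pr$. Both vectors are minimal with stabilizer $H$. The space $N_{x'}^H$ contains $\cc$ and has dimension $n$, so \eqref{prslice} reads $N_{x'}=\cc\oplus N'_{x'}$. We claim that
\begin{equation}\label{transv}
\g.x\cap N_{x'}=\{0\}.
\end{equation}
Set $\xi:=\Phi(x')$, $\h:=\mathrm{Lie}\,H$, and consider the $H$-invariant bilinear form
\[
\beta(y,y'):=\langle y.x,\,y'.\xi\rangle
\]
on $\g/\h$. It is symmetric, because $\beta(y,y')-\beta(y',y)=\langle[y,y'].x,\xi\rangle=0$. Let $\rf$ be its radical. Since $(\g.\xi)^0=N_{x'}$, the map $y\mapsto y.x$ is an isomorphism of $H$-modules from $\rf$ onto $\g.x\cap N_{x'}$. As $\g.x$ is orthogonal to $\cc$, this embeds $\rf$ into $N'_{x'}$.

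Call an $H$-module \emph{orthogonal} if it carries a nondegenerate invariant symmetric form. This happens if and only if dual simple modules occur in it with equal multiplicities, and simple modules of symplectic type occur with even multiplicities. Consequently, if a module and one of its quotients are orthogonal, so is the kernel. The trace form of $V$ is nondegenerate on $\g$ and on $\h$, which are stable under $*$. So $\g/\h$ is orthogonal. The quotient $(\g/\h)/\rf$ is orthogonal by means of $\beta$. Hence $\rf$ is orthogonal. If $\rf$ were nonzero, its quadratic form would extend to a nonconstant $H$-invariant polynomial on $N'_{x'}$, contradicting \eqref{prslice}. This proves \eqref{transv}.

Let $y_1,\dots,y_k$ be a basis of a complement of $\h$ in $\g$. For $x,x'\in\cc$ set
\[
\Delta(x):=y_1.x\wedge\dots\wedge y_k.x\in{\textstyle\bigwedge^k}V,\qquad
P(x,x'):=\bigl(\Delta(x)|\Delta(x')\bigr)=\det\bigl((y_i.x|y_j.x')\bigr).
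\]
Then $P$ is a polynomial on $\cc\times\bar\cc$, where $\bar\cc$ is the conjugate vector space. By \eqref{transv} it has no zero on $\cc_\pr\times\cc_\pr$. So the zero set of each irreducible factor of $P$ is contained in $(\cc\smallsetminus\cc_\pr)\times\bar\cc$ or in $\cc\times(\bar\cc\smallsetminus\cc_\pr)$. Such a factor depends on only one of the two variables. Thus $P(x,x')=P_1(x)P_2(x')$, and
\[
\bigl|(\Delta(x)|\Delta(x'))\bigr|^2=P(x,x')P(x',x)=P(x,x)P(x',x')=\|\Delta(x)\|^2\,\|\Delta(x')\|^2 .
\]
This is the equality case of the Cauchy--Schwarz inequality. The vectors $\Delta(x)$, $x\in\cc_\pr$, are therefore proportional, which means that $\g.x=\g.v_0$ for all $x\in\cc_\pr$. By density, $\cc\subset\cc_{v_0}$. Since $\dim\cc=n$, the space $\cc=\cc_{v_0}$ is a Cartan subspace.
\end{proof}

\begin{thm}\label{crit}
Let $V$ be a module over a connected reductive group. The following are equivalent:

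{\rm (i)} $V$ is polar;

{\rm (ii)} the morphism $\Rr\to X\times X^\vee$ is finite;

{\rm (iii)} condition \eqref{spade} holds.
\end{thm}

\begin{proof}
It is clear that (ii) implies (iii). Propositions~\ref{orth} and~\ref{tangent} show that (iii) implies (i).

Assume (i), and choose a Cartan subspace $\cc$ with $(\g.\cc|\cc)=0$. Let $v\in\cc$ be principal. By Theorem~\ref{dk}(i), $\cc$ is a subspace of $N_v$ annihilated by $\g_v$. The module $N_v'$ in \eqref{prslice} has no nonzero vector annihilated by $\g_v$, since such a vector would have a finite, hence closed, $G_v$-orbit. So $\cc=N_v^{G_v}$ and $\Xi_v=\Phi(\cc)$. Every principal orbit meets $\cc$, hence $\Rr$ is the closure of $q(\cc\oplus\Phi(\cc))$. The map $\cc\oplus\Phi(\cc)\to X\times X^\vee$ is finite, and (ii) follows.
\end{proof}

\section{Visible modules}\label{visible}

\subsection{Condition \eqref{spade}}

Suppose that $V$ is visible. Then
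\begin{equation}\label{lagr}
\Lambda\cap(\Nil\times V^*)=\bigsqcup_{\mathcal O\subset\Nil}T^*_{\mathcal O}V
\end{equation}
is a finite union of conormal bundles of orbits. Each of them is a smooth Lagrangian subvariety of $V\oplus V^*$, of dimension $\dim V$. This way of estimating the dimension of $\Lambda$ is used in \cite{Pa} and \cite[\S4]{BLLT}.

\begin{prop}\label{vispol}
A visible module is polar.
\end{prop}

\begin{proof}
We may assume that $G$ is connected and $n\geqslant1$. By Theorem~\ref{crit} it suffices to check \eqref{spade}. Let $\Lambda_1$ be the closure of
\[
\{(v,\xi)\mid v\in V_\pr,\ \xi\in(\g.v)^0\}.
\]
It is irreducible, of dimension $(n+\dim G/H)+(\dim V-\dim G/H)=\dim V+n$.

If $v$ is minimal and principal, then $(\g.v)^0=\Xi_v\oplus\Phi(N_v')$. By \eqref{prslice}, every $G_v$-orbit in the second summand has $0$ in its closure. So $q(\{v\}\times(\g.v)^0)=q(\{v\}\times\Xi_v)$. As $\Lambda_1$ is closed and $G$-stable, it follows that $q(\Lambda_1)=\Rr$.

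Let $Z$ be an irreducible component of $p^{-1}(0)$. Some component of the preimage of $Z$ in $\Lambda_1$ dominates $Z$. By the theorem on the dimension of fibres, this component has dimension at least
\[
\dim Z+\dim\Lambda_1-\dim\Rr=\dim Z+\dim V-n .
\]
It is contained in the variety \eqref{lagr}, whose dimension is $\dim V$. Hence $\dim Z\leqslant n$. The same argument applies to the visible module $V^*$ and gives the other half of \eqref{spade}.
\end{proof}

In the rest of this section $V$ is visible and $\cc$ is a Cartan subspace with $(\g.\cc|\cc)=0$. By Theorems~\ref{luna} and~\ref{dk}, every vector is conjugate to a \emph{normal form}
\[
s+u,\qquad s\in\cc,\quad u\in\Nil(N_s).
\]
The $G_s$-module $N_s$ is visible, because its nilpotent orbits correspond to the orbits in $\pi^{-1}(\pi(s))$.

\subsection{Jordan classes}

In this subsection $G$ is connected. For $s\in\cc$ set
\[
\zz_s:=N_s^{G_s},\qquad \zz_s^\bullet:=\{t\in\zz_s\mid G_t=G_s\}.
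\]
A Cartan subspace contains all fixed vectors, so $\zz_s\subset\cc$ by Theorem~\ref{dk}(iii). The set $\zz_s^\bullet$ is open in $\zz_s$. The next lemma says that the slice does not change along $\zz_s^\bullet$.

\begin{lm}\label{sameslice}
For $s\in\cc$ one has $\g.s=\g.\cc\cap(\g_s.\cc)^\perp$. Consequently, if $s,t\in\cc$ and $\g_t\subset\g_s$, then $N_t\subset N_s$.
\end{lm}

\begin{proof}
Let $y\in\g$, $y'\in\g_s$ and $x\in\cc$. Since $y'^*\in\g_s$, we have $(y.s|y'.x)=([y'^*,y].s|x)=0$. This proves one inclusion. Write $\cc=\cc_v$ with $v$ regular. Then $\g.\cc=\g.v$ and $\g_v\subset\g_s$. So $\g_s.\cc$ is a subspace of $\g.v$ of dimension at least $\dim\g_s-\dim\g_v$. Its orthogonal complement in $\g.v$ has dimension at most $\dim\g-\dim\g_s=\dim\g.s$.
\end{proof}

\begin{defi}
The \emph{Jordan class} of a vector with normal form $s+u$ is $G.(\zz_s^\bullet+u)$.
\end{defi}

This does not depend on the normal form. Indeed, let $s+u$ and $s'+u'$ be conjugate normal forms. The minimal vectors $s,s'$ lie in the same closed orbit, so $s'=k.s$ with $k\in K$. The element $k$ sends $N_s$ to $N_{s'}$ and $\zz_s^\bullet$ to $\zz_{s'}^\bullet$, and $k.u$ is $G_{s'}$-conjugate to $u'$ by Theorem~\ref{luna}(i). By Lemma~\ref{sameslice}, $t+u$ is a normal form for every $t\in\zz_s^\bullet$, and it defines the same class as $s+u$. So the Jordan classes form a partition of $V$.

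For a symmetric Lie algebra these are the Jordan $K$-classes of \cite{TY,Bu}. Part (ii) below is due to Le Barbier \cite{Le} in that case, and is proved in \cite{CES} for periodic gradings. The use of slices in its proof follows \cite{BH}.

\begin{prop}\label{jordan}
{\rm (i)} There are finitely many Jordan classes. The class $J$ of $s+u$ is irreducible, all its orbits have the same dimension $m$, and $\dim J=\dim\zz_s+m$.

{\rm (ii)} The closure of a Jordan class is a union of Jordan classes.
\end{prop}

\begin{proof}
(i) The map $\pi$ is finite on $\zz_s$, and $\zz_s$ has the dimension of the stratum of $\pi(s)$. So $\pi(\zz_s)$ is the closure of this stratum, and $\pi(\zz_s^\bullet)$ is the stratum itself. Every class lying over it thus has the form $G.(\zz_s^\bullet+u)$ with $u\in\Nil(N_s)$. There are finitely many strata, and finitely many $G_s$-orbits in $\Nil(N_s)$, which gives the finiteness. The stabilizer of $t+u$ is $(G_s)_u$ for all $t\in\zz_s^\bullet$. Finally, the fibres of $J\to\pi(\zz_s^\bullet)$ are finite unions of orbits, and the formula for $\dim J$ follows.

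(ii) Let $J$ be a class and $s+u\in\overline J$ a normal form. Set $L:=G_s$, $N:=N_s$, and fix $t\in\zz_s^\bullet$. We must show that $t+u\in\overline J$.

The map $G\times N\to V$ is smooth at $(1,s+u)$, so there is a sequence $p_j\in N\cap J$ converging to $s+u$. Write $p_j=l_j.(x_j+u_j)$, where $l_j\in L$ and $x_j+u_j$ is a normal form in the $L$-module $N$, with $x_j\in\cc$. The map $\cc\to N\qmod L$ is finite, and $s$ is the only point of its fibre because $L$ fixes $s$. Hence $x_j\to s$, and $x_j+\tau\to t$, where $\tau:=t-s\in N^L$.

Now apply Theorem~\ref{luna}(i) at $s$ and at $t$, recalling that $N_t=N$. For large $j$ it gives
\[
G_{x_j}=L_{x_j}=L_{x_j+\tau}=G_{x_j+\tau}.
\]
By Lemma~\ref{sameslice}, $N_{x_j}$ is contained in $N\cap(\lf.x_j)^\perp$, where $\lf=\mathrm{Lie}\,L$. These two spaces have the same dimension, so they are equal. Thus $x_j+u_j$ is also a normal form in $V$, and $x_j+\tau\in\zz_{x_j}^\bullet$. Therefore $p_j+\tau=l_j.(x_j+\tau+u_j)$ belongs to $J$. This sequence converges to $t+u$.
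\end{proof}

\subsection{Closed orbits in $\Lambda$}

Here $G$ need not be connected. Set $\cc^\vee:=\Phi(\cc)$, so that $\cc\oplus\cc^\vee\subset\Lambda$.

\begin{prop}\label{closed}
Every closed orbit of $\Lambda$ meets $\cc\oplus\cc^\vee$.
\end{prop}

\begin{proof}
We use induction on the rank. Let $G.(v,\xi)\subset\Lambda$ be closed.

Suppose first that $v\notin\Nil$. We may assume that $v=s+u$ is a normal form with $s\neq0$. Set $L:=G_s$, and let $\Lambda_L\subset N_s\oplus N_s^*$ be the zero fibre of the moment map of $L$. The map $G\times_LN_s\to V$ is \'etale along $s+\Nil(N_s)$. So restriction of linear forms to $N_s$ gives an isomorphism
\[
\Lambda\cap\bigl(\pi^{-1}(\pi(s))\times V^*\bigr)\cong G\times_L\Bigl(\Lambda_L\cap\bigl(\Nil(N_s)\times N_s^*\bigr)\Bigr).
\]
In particular the $L$-orbit of $(u,\xi|_{N_s})$ is closed. Since $0\neq s\in N_s^L$, the $L$-stable complement of $N_s^L$ in $N_s$ is a visible module of rank less than $n$. By induction and Theorem~\ref{dk}(iii), $(u,\xi|_{N_s})$ is $L$-conjugate to a pair $(x,\eta|_{N_s})$ with $x\in\cc$ and $\eta\in\cc^\vee$. The vector $x$ has a closed $L$-orbit and lies in $\Nil(N_s)$, so $x=0$. The corresponding point of $\Lambda$ is $(s,\eta)$, as required.

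The set $Y_0:=q(\cc\oplus\cc^\vee)$ is closed, because $\cc\oplus\cc^\vee$ is finite over $X\times X^\vee$. Suppose that $m:=(v,\xi)$ has a closed orbit and $q(m)\notin Y_0$. Then $m\neq0$. By the first part of the proof, the open subset $\Lambda\smallsetminus q^{-1}(Y_0)$ of $\Lambda$ is contained in $\Nil\times V^*$.

Let $Q:=G_m$, a reductive group with Lie algebra $\qq$. The fixed space $M:=(V\oplus V^*)^Q$ is symplectic. The moment map sends $M$ to the dual of $\g^Q/\qq^Q$. The map $y\mapsto y.m$ is injective on $\g^Q/\qq^Q$, so $\mu|_M$ is a submersion at $m$. Hence $\Lambda\cap M$ is smooth at $m$, and its tangent space $T$ is the symplectic orthogonal of $\g^Q.m$ in $M$. Near $m$, the variety $\Lambda\cap M$ lies in the finite union of Lagrangian subvarieties \eqref{lagr}. So $T$ is isotropic, which gives $T\subset\g^Q.m$. But $\Lambda\cap M$ is a cone, so $m\in T\subset\g.m$. By Euler's identity every homogeneous invariant of positive degree then vanishes at $m$. This is impossible for a nonzero vector with a closed orbit.
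\end{proof}

\section{Main theorem and remarks}\label{last}

\subsection{Main theorem}

\begin{thm}\label{main}
Let $V$ be a module over a complex reductive group $G$, and assume that its nullcone contains finitely many orbits.

{\rm (i)} The module $V$ is polar. If $\cc$ is a Cartan subspace and $W$ its Weyl group, the closed orbits are those which meet $\cc$, and $\C[V]^G\cong\C[\cc]^W$.

{\rm (ii)} If $G$ is connected, then $W$ is a complex reflection group, $\C[V]^G$ is a polynomial algebra, and $\C[V]$ is a free $\C[V]^G$-module.

{\rm (iii)} Let $G$ be connected and let $S\subset V^{(m)}$ be a sheet. Then $S$ is a finite union of Jordan classes, and exactly one of them, say $G.(\zz_s^\bullet+u)$, is dense in $S$. One has $\dim S=\dim\zz_s+m$ and $\pi(S)=\pi(\zz_s)$. In particular, $S$ contains a nilpotent orbit.

{\rm (iv)} The natural morphism
\[
(\cc\oplus\cc^\vee)/W\longrightarrow\bigl(\mu^{-1}(0)\qmod G\bigr)_{\mathrm{red}}
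\]
is finite and bijective. Hence the symplectic reduction of $V\oplus V^*$ is irreducible, and its normalization is $(\cc\oplus\cc^\vee)/W$.
\end{thm}

\begin{proof}
(i) Combine Proposition~\ref{vispol} with Theorem~\ref{dk}.

(ii) By Theorem~\ref{dk}(ii) and the theorem of Chevalley, Shephard and Todd, $\C[V]^G$ is generated by $n$ algebraically independent homogeneous polynomials. Their common zero set $\Nil$ meets the $n$-dimensional space $\cc$ only at $0$, so it has codimension $n$. The generators thus form a regular sequence in $\C[V]$, and freeness follows.

(iii) By Proposition~\ref{jordan}(i), $V^{(m)}$ is a finite union of irreducible Jordan classes. So $S=\overline J\cap V^{(m)}$ for one of them, $J=G.(\zz_s^\bullet+u)$. Two disjoint constructible subsets cannot both be dense in $S$, so $J$ is unique. Proposition~\ref{jordan} shows that $S$ is a union of classes and gives its dimension.

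The set $\overline J$ is closed and $G$-stable, so $\pi(\overline J)=\pi(\zz_s)$. Every fibre of $\overline J\to\pi(\zz_s)$ has dimension at least $m$, and is a finite union of orbits of dimension at most $m$. Each fibre therefore contains an orbit of dimension $m$, and this orbit lies in $S$. The fibre over $0$ gives a nilpotent orbit.

(iv) For any polar module this morphism is finite and injective \cite[\S3]{BLLT}. It is surjective by Proposition~\ref{closed}. A finite bijective morphism of complex varieties is birational, and the source is normal.
\end{proof}

\subsection{Remarks and comments}

(1) The converse of Theorem~\ref{main}(i) is false. The module $\C^3\oplus\C^3$ of $\mathrm{SL}_3$ has rank zero, so it is polar. The orbits of the pairs $(v,tv)$, for fixed $v\neq0$ and $t\in\C$, are distinct, so it is not visible. The exact condition for polarity is the one in Theorem~\ref{crit}.

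\smallskip

(2) Visibility cannot be replaced by equidimensionality in Theorem~\ref{main}(i). Let $\mathrm{SO}_k$, $k\geqslant3$, act on $V=\C^k\oplus\C^k\cong V^*$. The three scalar products generate the invariants and form a regular sequence. For a principal pair $v=(v_1,v_2)$ one finds
\[
\Xi_v=\{(av_1+bv_2,\ bv_1+cv_2)\mid a,b,c\in\C\}.
\]
Choose a nonzero isotropic vector $w=\alpha v_1+\beta v_2$. Then $(\alpha w,\beta w)$ is a nonzero element of $\Xi_v\cap\Nil^\vee$. By Corollary~\ref{nonil}(iii) and Theorem~\ref{crit}, $V$ is not polar. So our method cannot prove Popov's conjecture in full.

\smallskip

(3) The conjecture of \cite{BLLT} asserts that the morphism in Theorem~\ref{main}(iv) is an isomorphism for every visible polar module. By Theorem~\ref{main}, the word ``polar'' can be dropped from its statement, and the conjecture amounts to the normality of the reduced symplectic reduction. The reduced structure is needed, as the spin module of $\mathrm{Spin}_9$ shows \cite{BLLT}. In the same way, the main theorem of \cite{BLLT} now applies to every visible module which is stable and locally free.

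\smallskip

(4) Statement \eqref{transv} says that the tangent space of one principal orbit is transverse to the normal space of another. It can be read as an absence of conjugate points. For real orthogonal representations of compact groups, Di Scala and Olmos \cite{DO} deduce polarity from a hypothesis of this kind, by diagonalizing shape operators. In our setting the corresponding operators are complex symmetric, and need not a priori be diagonalizable. The factorization of $P$ in Proposition~\ref{tangent} takes the place of that step.

\smallskip

(5) Theorem~\ref{main}(iii) does not say which Jordan classes are dense in a sheet, nor when a sheet is smooth. For symmetric Lie algebras these questions are studied in \cite{Bu,BH} by means of Slodowy slices. They now make sense, with the same kind of data, for every visible module.

\end{document}
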